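\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Mot}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\tor}{\mathfrak t}
\newcommand{\bt}{\mathbf t}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
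\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{ex}[thm]{Example}
\newtheorem{sect}[thm]{}

\title[Deformations of Tate classes]{Deformations of Tate classes on abelian varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a polarized abelian variety over $\bar{\F}_p$, and let $G$ be the connected stabilizer of finitely many rational Tate classes on self-products of $X$. We prove that these classes extend, as Tate classes, over a family of finite type that contains the whole prime-to-$p$ Hecke orbit of $X$ under $G$. It follows that $X$ deforms together with the classes in a connected family whose monodromy consists of exactly those simple factors of $G$ that Frobenius does not centralize. These are characteristic $p$ counterparts of Mumford's families of Hodge type. There is no restriction on $p$, on $G$ or on the Newton polygon, and the families need not lift to characteristic zero.
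\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraic closure of $\F_p$ and $(X,\lambda)$ a polarized abelian variety over $k$. We write $\A$ for the ring of finite adeles prime to $p$ and put
$$T(X)=\prod_{\ell\ne p}T_\ell(X),\qquad V(X)=T(X)\otimes\Q .$$
We fix an isomorphism $\A(1)\cong\A$. Then $\lambda$ is a symplectic form on $V(X)$, and the cohomology of every self-product of $X$ embeds in a sum of tensor powers of $V(X)$. An element of $V(X)^{\otimes 2r}\subset \mathrm H^{2r}(X^{2r},\A)$ is called a {\sl rational Tate class} if it is the class of an algebraic cycle with rational coefficients. We write $\Fr$ for the Frobenius endomorphism of a model of $X$ over a sufficiently large finite field $\F_q$.

Tate classes that are not generated by divisors are called {\sl exotic}. They reflect multiplicative relations between the eigenvalues of $\Fr$. Zarhin \cite{Zarhin} proved that all Tate classes on all self-products of $X$ are generated in degrees bounded in terms of $\dim(X)$. By the recent proof of the Hodge conjecture for CM abelian varieties \cite{OpenAI} and earlier work of Milne \cite{Milne99}, the rational Tate classes span the $\ell$-adic ones for every $\ell\neq p$.

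In this paper we ask whether these classes move in families. Over $\C$ the answer is classical. An abelian variety with given Hodge classes lies in a family of Hodge type \cite{MumfordS}, whose base is a Shimura variety for the stabilizer $G$ of the classes. The classes are horizontal on this family, and it contains the whole Hecke orbit under $G$. The construction is transcendental. In characteristic $p$ it is available when $X$ and the classes lift to characteristic zero, but such a lift need not exist (Example \ref{example}). To state our results we need two definitions.

\begin{defn}
A {\bf triple} $(X,\lambda,\bt)$ is a polarized abelian variety over $k$ with a finite collection $\bt$ of elements of tensor powers of $V(X)$. It is {\bf rational} if $\bt$ consists of rational Tate classes. A {\bf family} of triples is a polarized abelian scheme $\mathcal X$ over a reduced $k$-scheme {\sl of finite type}, with a finite collection of global sections of tensor powers of the lisse sheaf $V(\mathcal X)$.
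\end{defn}

\begin{defn}
Given a triple, let $G_\ell$ be the identity component of the stabilizer of $\bt$ in $\Sp(V_\ell(X))$, and let $\g_\ell$ be its Lie algebra. Let $G(\A)$ be the group of those $\gamma\in\Sp(V(X))$ whose components lie in the groups $G_\ell(\Q_\ell)$. The lattice $\gamma T(X)$ defines an abelian variety $X_\gamma$ with a prime-to-$p$ quasi-isogeny to $X$. It inherits the polarization and the tensors, and the resulting triple is called a {\bf Hecke translate} of $(X,\lambda,\bt)$. A triple is {\bf bounded} if all its Hecke translates occur as fibers of a single family.
\end{defn}

Our main theorem is as follows.

\begin{thm}\label{mainHecke}
Every rational triple is bounded.
\end{thm}

In other words, the Tate classes have finite monodromy on the Zariski closure of their Hecke orbit. This bounds the orbit closure from above, and it allows us to construct deformations with prescribed monodromy. For a rational triple the Lie algebra $\g_\ell$ is reductive. Let $\g_\ell^+$ be the sum of those of its simple ideals that are not centralized by $\Fr$. The {\sl monodromy algebra} of an abelian scheme over a smooth connected $k$-variety $S$ is the Lie algebra of the Zariski closure of the image of $\pi_1(S,s)$ in $\GL(V_\ell)$.

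\begin{thm}\label{mainMonodromy}
Every rational triple $(X,\lambda,\bt)$ is a fiber of a family over a smooth connected $k$-variety whose monodromy algebra is $\g_\ell^+$ for all $\ell\ne p$.
\end{thm}

Thus $X$ has a non-isotrivial deformation that preserves the given Tate classes, exotic or not, as soon as Frobenius is not central in their connected stabilizer. The Tate classes that survive on the geometric generic fiber are precisely those annihilated by $\g_\ell^+$.

\begin{cor}\label{mainLie}
Let $(\h_\ell)_{\ell\neq p}$ be semisimple Lie subalgebras of $\mathfrak{sp}(V_\ell(X))$ that form the image of a rational Tate class in $\End(\End(V(X)))$. Suppose that $\Fr$ centralizes no nonzero ideal of $\h_\ell$. Then $(X,\lambda)$ is a fiber of a polarized abelian scheme over a smooth connected $k$-variety with monodromy algebra $\h_\ell$ for all $\ell\ne p$.
\end{cor}

\begin{rems}
\begin{itemize}
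\item[]
\item[(i)] The closest earlier work is that of B\"ultel \cite{Bultel}. In response to a question of Pink, he constructed abelian schemes in characteristic $p$ with monodromy that is impossible over $\C$, including type $G_2$. In our theorems the abelian variety and the classes are given in advance and are arbitrary. Hecke orbits inside reductions of Shimura varieties are studied in \cite{Chai,ChaiOort,DvH}. There the upper bound comes for free, and the problem is to prove density. See \cite{Jiang,Grammatica} for related work on Tate-linear subvarieties.
\item[(ii)] Our proofs use the main theorem of the preprint \cite{OpenAI}, through Theorem \ref{input} below.
\item[(iii)] We do not prove that the extended classes are algebraic on the generic fiber, which would be a case of the Tate conjecture over function fields. Nor do we prove the analogue of the finiteness theorem of \cite{CDK}, which would treat all classes of bounded norm at once.
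\end{itemize}
\end{rems}

The proof of Theorem \ref{mainHecke} has three steps, which follow the preliminaries of Section \ref{prelim}. In Section \ref{hecke} we observe that the Hecke orbit is finite if Frobenius is central. In Section \ref{curves} we prove that boundedness propagates along curves. The method, counting sections on a cover in order to bound its degree, goes back to Napier and Ramachandran \cite{NR}, who applied it to Nori's weak Lefschetz theorem \cite{Nori}. In Section \ref{roots} we join a self-product of $X$, one root at a time, to a point where Frobenius is central. Here we combine Mumford's tensor product construction \cite{MumfordS} with Frobenius twists, an idea that is also behind B\"ultel's examples. The passage to a self-product is akin to the Hilbert trick of Chai and Oort \cite{ChaiOort}. Section \ref{proofs} contains the proofs of the main results.

Throughout, $\ell$ is a prime different from $p$, and $n_0\ge3$ is a fixed integer prime to $p$. We put $\End^0(X)=\End(X)\otimes\Q$.

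\section{Preliminaries}\label{prelim}

\begin{thm}\label{input}
\begin{itemize}
\item[]
\item[(i)] Every rational Hodge class on a complex abelian variety of CM type is algebraic \cite[Th.~1.1]{OpenAI}.
\item[(ii)] On an abelian variety over $k$, numerical and $\ell$-adic homological equivalence coincide, and the space of rational algebraic classes tensored with $\Q_\ell$ maps isomorphically onto the space of Tate classes.
\item[(iii)] The standard conjecture of Hodge type holds for abelian varieties over $k$.
\end{itemize}
\end{thm}

Milne deduced (ii) and (iii) from (i) in \cite{Milne99,Milne02}; see \cite[Th.~3.1 and 3.6]{Milne26}.

\begin{sect}\label{motives}{\bf Motives}.
We identify $\C$ with an algebraic closure of the fraction field $K_0$ of the Witt ring of $k$. Let $v$ be the resulting valuation of $\C$. Fix an automorphism $\varphi$ of $\C$ that extends the Frobenius automorphism of $K_0$.

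Let $\Mot$ be the category of motives over $k$ generated by abelian varieties and Tate twists. The motive $h_1(X)$ has realization $V(X)$. We use Theorem \ref{input} in the following form \cite{Milne99,Milne02}.

The category $\Mot$ is semisimple and Tannakian, and $\Hom(M,M')\otimes\Q_\ell$ is the space of maps $M_\ell\to M'_\ell$ that commute with a power of Frobenius. Reduction at $v$ is a tensor functor from polarizable CM Hodge structures to $\Mot$, compatible with \'etale realizations. Finally, $\Mot$ is polarized. Its {\sl positive forms} include Riemann forms and reductions of Hodge polarizations. They are nondegenerate and are preserved by sums, tensor products, duals and restriction to submotives. The adjoint $f^*$ of a nonzero morphism with respect to positive forms satisfies $\tr(ff^*)>0$.

In particular, the form $\tr(ab^*)$ on the motive $\End(h_1(X))$ is positive. So the trace form is nondegenerate on every $*$-stable submotive. The Lie algebra of the unipotent radical of a linear group lies in the kernel of the trace form. Hence {\sl a linear group whose Lie algebra is the realization of a $*$-stable submotive is reductive}. This applies to the groups $G_\ell$ of a rational triple, because the $\g_\ell$ are the realizations of a submotive $\g$, the annihilator of $\bt$ in $\mathfrak{sp}(h_1(X))$.
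\end{sect}

\begin{sect}\label{slopes}{\bf Slopes and types}.
Let $L\subset\C$ be a CM field that is Galois over $\Q$, and let $F$ be its maximal real subfield. Put $\Sigma=\Gal(L/\Q)$ and let $\mathcal D\subset\Sigma$ be the decomposition group of $v$. Let $\Mot_L$ be the category of motives with an action of $L$. Its unit object is denoted by $L$, and ranks, traces and tensor products in it are taken over $L$. Two positive Hermitian forms on an object of rank one differ by a totally positive element of $F$.

If Frobenius acts on an object of $\Mot_L$ as a scalar $\pi\in L$, we define its {\sl slope} by
$$s(\sigma)=v(\sigma\pi)/v(q),\qquad \sigma\in\Sigma .$$
This function is constant on the cosets $\mathcal D\sigma$, and it determines $\pi$ up to a root of unity. So by Subsection \ref{motives}, such an object is a sum of copies of any rank one object with the same slope.

Let $H$ be a Hodge structure with an action of $L$. Its {\sl types at} $\sigma$ are the integers $r$ such that $H\otimes_{L,\sigma}\C$ has a nonzero component of Hodge type $(-r,\,\cdot\,)$. Every function $a\colon\Sigma\to\Z$ with $a(\sigma)+a(\bar\sigma)$ constant is the type of a polarizable Hodge structure of rank one. By the Shimura--Taniyama formula \cite{Tate}, the slope of its reduction at $\sigma$ is the average of $a$ over $\mathcal D\sigma$. A {\sl CM type} is a function $n\colon\Sigma\to\{0,1\}$ with $n(\sigma)+n(\bar\sigma)=1$.
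\end{sect}

\begin{lem}\label{endo}
Let $B$ be an abelian scheme over a smooth connected curve over $k$, and let $\varepsilon$ be an endomorphism of the sheaf $V(B)$. If $\varepsilon_x\in\End^0(B_x)$ for one closed point $x$, then $\varepsilon\in\End^0(B)$.
\end{lem}

\begin{proof}
The operator $\varepsilon_x$ commutes with the geometric fundamental group and with a power of Frobenius at $x$. By the theorem of Zarhin and Mori on endomorphisms over function fields \cite{Zarhin75,MB}, its $\ell$-component lies in $\End^0(B)\otimes\Q_\ell$. The intersection of this space with $\End^0(B_x)$ is $\End^0(B)$. Thus $\varepsilon$ agrees with an element of $\End^0(B)$ at $x$, and hence everywhere.
\end{proof}

\section{Hecke translates}\label{hecke}

\begin{lem}\label{isog}
Let $(X,\lambda,\bt)$ and $(X',\lambda',\bt')$ be triples. Let $f\colon X\to X'$ be an isogeny such that $f^*\lambda'\in\Q_{>0}\lambda$ and $f$ carries each member of $\bt$ to a nonzero rational multiple of the corresponding member of $\bt'$. If one triple is bounded, so is the other.
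\end{lem}

\begin{proof}
The relation is symmetric, so we may assume that all $X_\gamma$ are fibers of one family. The map $f$ induces isogenies $X_\gamma\to X'_\gamma$ of degree $\deg(f)$. Write $f^*\lambda'=c\lambda$. Consider the quotients of the fibers by subgroup schemes of order $\deg(f)$ to which $c$ times the polarization descends. They are parametrized by a scheme of finite type, and the universal quotient inherits the global sections.
\end{proof}

Hence we may speak of boundedness for abelian varieties up to isogeny, with polarizations up to positive rational factors.

\begin{lem}\label{factor}
Let $(X,\lambda,\bt)$ and $(X',\lambda',\bt')$ be triples with
$$(X',\lambda')=(X,\lambda)\times(X'',\lambda'').$$
Suppose that the members of $\bt$ are rational linear combinations of the projections of members of $\bt'$, and that every $\gamma\in G(\A)$ extends to an element $(\gamma,\gamma'')\in G'(\A)$. If $(X',\lambda',\bt')$ is bounded, so is $(X,\lambda,\bt)$.
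\end{lem}

\begin{proof}
Let $\mathcal X'$ be a family containing the translates of $X'$. Let $\mathcal X$ and $\mathcal X''$ be the universal polarized abelian schemes with level $n_0$ structure, of the same dimensions and degrees as $X$ and $X''$. Over the product of the three bases, the polarized isomorphisms $\mathcal X\times\mathcal X''\cong\mathcal X'$ form a scheme of finite type. On it, we project the global sections of $\mathcal X'$ to the first factor and take the given linear combinations. The resulting family contains every $X_\gamma$, because $X_\gamma\times X''_{\gamma''}$ is a translate of $X'$.
\end{proof}

\begin{lem}\label{central}
If $\Fr$ acts trivially on the motive $\g$ of a rational triple, then the triple has only finitely many Hecke translates up to isomorphism. In particular, it is bounded.
\end{lem}

\begin{proof}
Let $I$ be the identity component of the algebraic $\Q$-group of units of $\End^0(X)$ that preserve $\lambda$ and $\bt$. By Theorem \ref{input}(ii), $I_{\Q_\ell}$ is the connected centralizer of $\Fr$ in $G_\ell$. Under our assumption $I(\A)=G(\A)$. Let $K^p$ be the stabilizer of $T(X)$ in this group, and put $K_p=I(\Q_p)\cap(\End(X)\otimes\Z_p)^*$. The isomorphism class of the translate by $\gamma$ depends only on the class of $\gamma$ in
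$$I(\Q)\backslash I(\A\times\Q_p)/K^pK_p .$$
This set is finite \cite{Borel}.
\end{proof}

\section{Boundedness along curves}\label{curves}

The triples in this section need not be rational.

\begin{sect}\label{tower}{\bf The tower}.
Fix the dimension, the degree of the polarization and the degrees $d_i$ of the tensors. Let $M$ be the corresponding moduli scheme over $k$ with level $n_0$ structure, and $\mathcal X$ the universal abelian scheme. For $n$ prime to $p$, let $M_n\to M$ be the finite \'etale cover that represents the sheaf $\bigoplus_i (T(\mathcal X)/n)^{\otimes d_i}$. We order the integers $n$ by divisibility and put $M_\infty=\varprojlim M_n(k)$.

A {\sl horizontal map} from a reduced $k$-scheme $S$ of finite type is a compatible system of morphisms $S\to M_n$. If $S$ is connected, two horizontal maps over the same morphism $S\to M$ that agree at one point are equal. We call a subset of $M_\infty$ {\sl bounded} if it lies in the image of a horizontal map.

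After multiplying the tensors of a triple by an integer, we may assume that they lie in tensor powers of $T(X)$. The same then holds for all translates. The triple is bounded if and only if its translates, with all their level $n_0$ structures, form a bounded subset of $M_\infty$.
\end{sect}

\begin{lem}\label{tidy}
\begin{itemize}
\item[]
\item[(i)] Given horizontal maps from $S$ and $S'$, there is an $n$ such that points $s\in S(k)$ and $s'\in S'(k)$ with the same image in $M_n$ have the same image in $M_\infty$.
\item[(ii)] Every bounded set lies in the image of a horizontal map from a scheme $W$ such that $W\to M_n$ is a closed immersion for all sufficiently divisible $n$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The scheme $S\times_MS'$ has finitely many connected components. On each of them the difference of the two collections of tensors either vanishes identically, or vanishes nowhere modulo some $n$.

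(ii) We may assume that the set is covered by a disjoint union $S$ of normal varieties. A section of a finite \'etale cover extends from a dense open subset of a normal variety to the whole variety. So, replacing $S$ by a normal relative compactification, we may assume that $S\to M$ is proper. Let $W_n\subset M_n$ be its image, a reduced closed subscheme. Choose $n$ as in (i) for $S'=S$. For every multiple $n'$ of $n$ the map $W_{n'}\to W_n$ is finite, unramified and bijective on $k$-points. It is therefore an isomorphism, and we take $W=W_n$.
\end{proof}

Now suppose that the polarization is principal. Let $M^*$ be the minimal compactification of $M$, with its ample Hodge line bundle $\omega$ \cite[Ch.~V]{FC}. Let $C\to M$ be a morphism from a smooth connected curve. Its {\sl height} $\mathrm{ht}(C)$ is the degree of $\omega$ on the smooth completion of $C$. The level structure forces semistable reduction, and $\mathrm{ht}(C)$ is the degree of the Hodge bundle of the N\'eron model. Hence it is invariant under prime-to-$p$ isogenies and is multiplied by the degree in finite covers.

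\begin{prop}\label{schwarz}
Let $\Omega\subset M_\infty$ be a bounded set and $b$ a positive integer. Let $\{C_j\}$ be any collection of smooth connected curves with horizontal maps. Suppose that
\begin{equation}\label{ratio}
\mathrm{ht}(C_j)<b\cdot\#\{z\in C_j(k)\mid z \text{ maps into }\Omega\}\qquad\text{for all } j .
\end{equation}
Then the union of the images of the $C_j$ in $M_\infty$ is bounded.
\end{prop}

\begin{proof}
Call the points counted in \eqref{ratio} {\sl marked}. Every $C_j$ has at least one. By Lemma \ref{tidy}(ii), $\Omega$ is covered by a horizontal map from a closed subscheme $W\subset M_{n_1}$. From now on $n$ runs over the multiples of $n_1$.

{\bf Step 1. Reductions.} Let $Z\subset M_{n_1}$ be the closure of the union of the images of the curves. We argue by induction on $D=\dim(Z)$. Splitting the collection into finitely many parts, we may assume that $Z$ is irreducible.

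Suppose that $Z\subset W$, as is the case when $D=0$. Then the horizontal map of $C_j$ agrees with the one induced from $W$ at a marked point, hence everywhere, and we are done. So let $Z\not\subset W$. By induction we may discard the curves that map into a given proper closed subset of $Z$. Thus we may assume that all $C_j$ lift to the normalization $S$ of $Z$.

Each $C_j$ then lifts to $S_n=S\times_{M_{n_1}}M_n$. Let $S'_n$ be the union of those connected components of $S_n$ in which these lifts are Zariski dense, and let $\deg_n$ be its degree over $S$. The maps $S'_{n'}\to S'_n$ are finite, \'etale and surjective.

{\bf Step 2. It suffices to bound $\deg_n$.} If these degrees are bounded, the $S'_n$ stabilize to a scheme $S'$ with a horizontal map. Choose $n$ such that $S'_n=S'$ and Lemma \ref{tidy}(i) holds for $S'$ and $W$. A curve $C_j$ that lifts into $S'_n$ acquires a second horizontal map from $S'$, which agrees with its own at level $n$. By the choice of $n$ the two agree at a marked point, and hence everywhere. So these curves are covered by $S'$. The remaining curves lie in a closed subset of $S_n$ of dimension less than $D$, and the induction hypothesis applies to them.

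{\bf Step 3. Counting sections.} Let $Z^*$ be the closure of $Z$ in the normalization of $M^*$ in $M_{n_1}$. Blow up the closure of the scheme $W\cap Z$ and apply de Jong's theorem \cite{deJong}. We get an alteration $Y\to Z^*$, with $Y$ smooth and projective, that has the following properties. Let $Y^\circ$ be the preimage of $Z$. Then the scheme-theoretic preimage of $W$ in $Y^\circ$ is the restriction of a divisor $\sum e_iE_i$ whose prime components $E_i$ meet $Y^\circ$. Moreover, $(Y\setminus Y^\circ)\cup\bigcup E_i$ is a divisor with strict normal crossings. The pullback $\mathcal L$ of $\omega$ to $Y$ is nef and big.

Let $\pi\colon Y_n\to Y$ be the normalization of $Y$ in $Y^\circ\times_SS_n$. The horizontal map of $W$ lifts each $E_i$ to a prime divisor $E_{i,n}\subset Y_n$ that is birational to $E_i$. Put $E^{(n)}=\sum e_iE_{i,n}$.

We claim that $\pi$ is \'etale along $E_{i,n}$. By semistable reduction, $\pi$ is tamely ramified along the boundary $Y\setminus Y^\circ$. By Abhyankar's lemma, over a strict henselization of $Y$ at a point of $E_i$, each component of $Y_n$ is dominated by a cover obtained by extracting roots of the boundary coordinates. The preimage of $E_i$ in such a component is irreducible, and its degree over $E_i$ is the degree of the component. For a component that meets $E_{i,n}$ this degree is $1$, which proves the claim. Consequently $E_{i,n}$ is a Cartier divisor, isomorphic to $E_i$ and with the same normal bundle.

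Let $Y'_n\subset Y_n$ be the union of the components that lie over $S'_n$. For fixed $n$ and $m\to\infty$,
\begin{equation}\label{volume}
h^0(Y'_n,m\mathcal L)=\deg_n\cdot\,(\mathcal L^D)\,\frac{m^D}{D!}+o(m^D).
\end{equation}
Subtracting the prime divisors $E_{i,n}$ one at a time, we obtain
\begin{equation}\label{cost}
\begin{split}
h^0(Y'_n,m\mathcal L)&-h^0(Y'_n,m\mathcal L-bmE^{(n)})\\
&\le\sum_i\ \sum_{0\le r<bme_i}h^0\bigl(E_i,(m\mathcal L-rE_i)|_{E_i}\bigr)\le c\,m^D .
\end{split}
\end{equation}
The double sum is computed on $Y$, so the constant $c$ does {\sl not} depend on $n$.

{\bf Step 4. Vanishing.} We claim that $h^0(Y'_n,m\mathcal L-bmE^{(n)})=0$ for $m>0$. Consider the curves $C_j$ that lift into $S'_n$, do not map into $W$, and meet a fixed dense open subset of $S$ over which $Y^\circ$ is finite and flat. Let $C'$ be the normalization of a component of $C_j\times_SY^\circ$ that dominates $C_j$, and let $\kappa$ be its degree over $C_j$. The images of all these curves $C'$ are dense in $Y'_n$.

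On the completion of $C'$ the bundle $\mathcal L$ has degree $\kappa\cdot\mathrm{ht}(C_j)$. Let $z\in C'$ lie over a marked point. Its image in $Y_n$ lies on the section given by $W$. So, near this image, $E^{(n)}$ is the scheme-theoretic preimage of $W$. The pullback to $C_j$ of the ideal of $W$ vanishes at the marked point. Hence the multiplicity of $E^{(n)}|_{C'}$ at $z$ is at least the ramification index of $z$ over $C_j$. Summing over $z$, we see that the degree of $E^{(n)}$ on the completion of $C'$ is at least $\kappa$ times the number of marked points. By \eqref{ratio}, $m\mathcal L-bmE^{(n)}$ has negative degree there. Every section therefore vanishes on all the curves $C'$, which proves the claim.

Now \eqref{volume} and \eqref{cost} give $\deg_n\le c\,D!/(\mathcal L^D)$, and Step 2 ends the proof.
\end{proof}

\begin{cor}\label{propagate}
In a family of triples over a smooth connected curve $C$, if one closed fiber is bounded then all closed fibers are bounded.
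\end{cor}

\begin{proof}
After a finite cover of $C$, the polarization is the pullback of a principal one under an isogeny \cite[Sect.~23]{MumfordAV}. By Lemma \ref{isog} we may therefore assume that it is principal. We may also assume that the tensors are integral and that there is a level $n_0$ structure.

Let $X$ be a bounded fiber, over $y\in C(k)$, and let $\Omega$ be the set of its translates with level structures. The group $\pi_1(C,y)$ preserves $T(X)$ and normalizes $G(\A)$. Hence it acts, with finite orbits, on the set of lattices $\gamma T(X)$ equipped with level $n_0$ structures. Each orbit defines a connected finite \'etale cover $C_j\to C$ with a horizontal map. All $\deg(C_j/C)$ points over $y$ map into $\Omega$, and $\mathrm{ht}(C_j)=\deg(C_j/C)\,\mathrm{ht}(C)$. So Proposition \ref{schwarz} applies with any $b>\mathrm{ht}(C)$. By parallel transport, every translate of every fiber occurs on some $C_j$.
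\end{proof}

\section{Moving Frobenius along a root}\label{roots}

We keep the notation of Subsection \ref{slopes}.

\begin{defn}
An {\bf $L$-triple} consists of the following data.
\begin{itemize}
\item[(i)] A polarized abelian variety $(X,\lambda)$ over $k$, up to isogeny, with an action of $L$ on which the Rosati involution is complex conjugation. We put $V=h_1(X)\in\Mot_L$.
\item[(ii)] Finitely many morphisms $u_i\colon L(r_i)\to V^{\otimes 2r_i}$ in $\Mot_L$ whose annihilator $\g_V\subset\End_L(V)$ is a $*$-stable submotive.
\end{itemize}
Its {\sl underlying triple} has as tensors the $u_i$ and a $\Q$-basis of $L\subset\End^0(X)$. Here a tensor product over $L$ is viewed as a direct summand of the tensor product over $\Q$. An $L$-triple is {\bf bounded} if its underlying triple is.
\end{defn}

\begin{rem}\label{enlarge}
Let $L\subset L'$ be Galois CM fields. An $L$-triple gives an $L'$-triple with motive $V\otimes_LL'$, tensors $u_i\otimes1$, and the polarization obtained from the Hermitian trace form of $L'/L$. The submotive $V\otimes 1$ is an orthogonal direct summand, and the projection of $u_i\otimes 1$ is $[L':L]^{1-2r_i}u_i$. By Lemmas \ref{isog} and \ref{factor}, the $L$-triple is bounded if the $L'$-triple is.

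In the same way a rational triple $(X,\lambda,\bt)$ gives an $L$-triple with $V=h_1(X)\otimes L$, whose tensors are $\bt$ and the tensor dual to $\lambda$. Here $\g_V=\g\otimes L$. The rational triple is bounded if this $L$-triple is.
\end{rem}

\begin{sect}{\bf The Frobenius class}.
Fix a prime $\ell_0\neq p$ and an embedding $\bar\Q\subset\bar\Q_{\ell_0}$. For an $L$-triple, let $\mathbf V$ be the corresponding $\bar\Q_{\ell_0}$-linear realization of $V\in\Mot_L$. Let $\mathbf G\subset\GL(\mathbf V)$ be the connected stabilizer of the $u_i$. It is reductive by Subsection \ref{motives}. Choose a maximal torus $\mathbf T\subset\mathbf G$.

For suitable large $q$, the operator $q^{-1/2}\Fr$ is a semisimple element of $\mathbf G$ with algebraic eigenvalues. Conjugating it into $\mathbf T$ and dividing by $\log_pq$, we get an element
$$\xi\in X_*(\mathbf T)\otimes(\bar\Q^{*}\otimes\Q),$$
which we write additively and call the {\sl Frobenius class}. It is well defined up to the Weyl group and does not change when $L$ is enlarged. For a root $\alpha$ and a rational number $\theta\in[0,1]$ we put
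$$r_{\alpha,\theta}(\xi)=\xi-\theta\,\alpha^\vee\otimes\alpha(\xi).$$
\end{sect}

\begin{prop}\label{step}
Consider an $L$-triple with Frobenius class $\xi$, a root $\alpha$, and a rational number $\theta\in[0,1]$. After enlarging $L$, there is a second $L$-triple with the following properties.
\begin{itemize}
\item[(i)] Under an isomorphism of the spaces $\mathbf V$ that matches the tensors $u_i$, its Frobenius class is $r_{\alpha,\theta}(\xi)$.
\item[(ii)] If the second $L$-triple is bounded, so is the first.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $\alpha(\xi)\ne0$. By Remark \ref{enlarge} we are free to enlarge $L$.

{\bf Step 1. The root subgroup.} Let $\mathfrak i=\Hom(L,\g_V)\subset\End^0(X)$, and let $\tor\subset\mathfrak i$ be maximal among commutative $*$-stable $L$-subalgebras. It is spanned by self-adjoint elements, which are semisimple and have totally real eigenvalues. Its centralizer in $\mathfrak i$ is $*$-stable, and so equals $\tor$ by maximality. The realization of $\mathfrak i$ is the centralizer of $\Fr$ in $\mathrm{Lie}(\mathbf G)$. Hence $\tor$ defines a maximal torus of $\mathbf G$ containing a power of $q^{-1/2}\Fr$. After a conjugation we may assume that this torus is $\mathbf T$ and that this element gives $\xi$.

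Enlarge $L$ so that it contains the eigenvalues of $\Fr$ and of all elements of $\tor$. The root space of $\alpha$ is then a submotive $A\subset\g_V$ of rank one, and its adjoint $A^*$ is the root space of $-\alpha$. Let $z_\alpha\in\tor$ be dual to $\alpha$ under the trace form. It is self-adjoint, so $\alpha(z_\alpha)=\tr(z_\alpha^2)$ is totally positive. For $e,e'$ in a realization of $A$ we have $[e,e'^*]=\tr(ee'^*)z_\alpha$. Thus
$$[e,e'^*]=\langle e,e'\rangle\,\alpha^\vee,\qquad\text{where}\quad \langle e,e'\rangle=\tfrac12\alpha(z_\alpha)\tr(ee'^*),$$
and $\langle\ ,\ \rangle$ is a positive Hermitian form on $A$.

Let $U=L\oplus A$ be the orthogonal sum. The displayed formula says that the inclusion of $A\subset\mathfrak{sl}(U)$ into $\g_V$ extends to a homomorphism $\rho\colon\mathfrak{sl}(U)\to\g_V$ that commutes with $*$. In realizations, $\rho$ integrates to an action of $\SL(U)$ on $V$ that fixes the $u_i$, and $\rho(\diag(z^{-1},z))=\alpha^\vee(z)$. The subgroup $\SU(U)$ also preserves $\lambda$.

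Passing to lowest weight vectors, we obtain an $\mathfrak{sl}(U)$-equivariant isomorphism in $\Mot_L$
\begin{equation}\label{strings}
V\cong\bigoplus_iN_i\otimes\Sym^{m_i}U,
\end{equation}
where Frobenius acts on each $N_i$ as a scalar. Let $s_i$ be the slope of $N_i$ and $\delta$ the slope of $A$. Then $\delta\neq0$, $\delta(\bar\sigma)=-\delta(\sigma)$ and $s_i(\bar\sigma)=1-s_i(\sigma)$. Since $V$ is the motive of an abelian variety,
\begin{equation}\label{range}
0\le s_i\le1,\qquad 0\le s_i+m_i\delta\le1 .
\end{equation}
Number the summands so that $m=m_0$ is the largest $m_i$. Then $m\geq1$ and $|\delta|\le1/m$.

{\bf Step 2. Choice of types.} Choose $\nu\geq1$ such that $\nu/m$ and all values of $\nu\delta/2$, $\nu\theta\delta$ and $\nu s_i$ are integers. Enlarge $L$ so that $\nu$ divides the residue degree of $p$ in $F$. Then $\nu$ divides the order of $\varphi|_F$, so there is a function $\iota\colon\Sigma\to\Z/\nu$ with
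$$\iota(\varphi\sigma)=\iota(\sigma)+1,\qquad \iota(\bar\sigma)=\iota(\sigma).$$
It takes all values equally often on each coset $\mathcal D\sigma$. Represent its values by integers in $[0,\nu)$. Put $a(\sigma)=\mathrm{sign}\,\delta(\sigma)$ if $\iota(\sigma)<\nu|\delta(\sigma)|$, and $a(\sigma)=0$ otherwise. Define $a'$ in the same way with $\nu\theta$ in place of $\nu$, and put $a''=a-a'$. The averages of $a,a',a''$ over the cosets are $\delta$, $\theta\delta$, $(1-\theta)\delta$.

For $0\le j<m$ put $\varphi_j=\varphi^{j\nu/m}$ and $a_j(\sigma)=a(\varphi_j^{-1}\sigma)$. Since $|\delta|\le1/m$, {\sl the functions $a_j$ have disjoint supports}.

For each $i$ there is a CM type $n_i$ with average $s_i$ such that $n_i+a_j$ is a CM type for all $j<m_i$. Indeed, on a coset stable under complex conjugation we have $\delta=0$ and $s_i=1/2$, and any choice will do. From each pair of distinct conjugate cosets select one with $\delta\ge0$. The supports of the $a_j$ with $j<m_i$ occupy the proportion $m_i\delta$ of it. By \eqref{range} their complement contains a subset of proportion $s_i$. Let $n_i$ be its characteristic function on this coset, and put $n_i(\bar\sigma)=1-n_i(\sigma)$.

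Let $\tilde N_i$ be a complex abelian variety of CM type $n_i$. By Subsection \ref{slopes}, after refining \eqref{strings} we may identify $N_i$ with the reduction of $\mathrm H_1(\tilde N_i)$.

{\bf Step 3. A Shimura variety with two special points.} Let $\tilde A$ be the Hodge structure of rank one and type $a$. Its reduction is isomorphic to $A$. Scaling its polarization by a totally positive element, we make this isomorphism an isometry. The Hermitian space $H$ underlying $L\oplus\tilde A$ has signature $(1,1)$ at the real places of $F$ where $a\neq0$, and is positive definite at the others. Choose a negative line at each place of the first kind. Giving it type $a(\sigma)$ and its orthogonal complement type $0$, we get a polarized Hodge structure on $H$.

These structures are parametrized by a product of at least two discs. Its quotient $S$ by a sufficiently small arithmetic subgroup of $\SU(H)$ is a smooth connected quasi-projective variety. It carries a variation of Hodge structure $\U$, and $\mathrm H_1(\tilde N_0)\otimes_L\U$ is the homology of a polarized abelian scheme $P$ over $S$ with level $n_0$ structure. The variation $\det\U$ is constant, of type $a$.

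Let $\tilde x\in S$ be the point given by $L\oplus\tilde A$. By weak approximation, $H$ contains a vector of nonzero norm whose norm is negative exactly at the places where $a'\ne0$. This vector and its orthogonal complement define a second CM point $\tilde y\in S$. The fiber of $\U$ at $\tilde y$ is a sum of two rank one structures, of types $a'$ and $a''$.

{\bf Step 4. A complete curve through $\tilde x$ and $\tilde y$.} By Zarhin's trick \cite{MB}, $(P\times P^\vee)^4$ has a principal polarization. It defines a finite morphism from $S$ to a Siegel moduli space. Let $R$ be the valuation ring of a sufficiently large finite extension $K$ of $K_0$. Take the closure of the image of $S$ in the minimal compactification over $R$, and let $\mathcal S$ be its normalization in $S$.

If $P$ has bad semistable reduction at a discrete valuation, then $L$ acts on the rational character group of the toric part. Since $\dim(P)=[L:\Q]$, the reduction is purely toric. So the boundary of $\mathcal S$ lies over the lowest stratum and is finite over $R$. The CM points $\tilde x$ and $\tilde y$ extend to sections that miss the boundary. Choose $\dim(S)-1$ hypersurfaces of large degree in $\mathcal S$ that contain both sections and miss the closed points of the boundary. Such choices are Zariski dense among the hypersurfaces over $K$ through $\tilde x$ and $\tilde y$. By Bertini's theorem we may assume that they cut out a geometrically irreducible curve in the generic fiber. The closure of this curve misses the boundary.

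Let $C$ be its normalization. Enlarging $K$, choose a proper semistable model $\mathcal C$ of $C$ that maps to $\mathcal S$, and lift $\tilde x,\tilde y$ to $C(K)$. Then $(P\times P^\vee)^4$ extends to an abelian scheme over $\mathcal C$. Hence the \'etale realization
$$V(\tilde N_0)^{-1}\otimes_LV(P)$$
of $\U$ extends to a lisse sheaf on $\mathcal C$, again denoted by $\U$. The ring $R$ is strictly henselian and the fibers of $\mathcal C$ are reduced, so $\pi_1(C_\C)\to\pi_1(\mathcal C)$ is surjective. Therefore the monodromy of $\U$ lies in $\SU(H)(\A)$.

The special fiber $Z$ of $\mathcal C$ is connected. Let $x,y\in Z(k)$ be the reductions of $\tilde x,\tilde y$. The stalks of $\U$ there are the realizations of the motives $U$ and $U'=A'\oplus A''$, where $A'$ and $A''$ have slopes $\theta\delta$ and $(1-\theta)\delta$. Parallel transport
\begin{equation}\label{det}
\det U\longrightarrow\det U'
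\end{equation}
is the reduction of an isomorphism of CM Hodge structures. So it is an isomorphism in $\Mot_L$.

{\bf Step 5. The tensor product.} Apply $\varphi_j$ to $C$, $\mathcal C$, $P$ and $\tilde N_0$. On $C_j=\varphi_jC$ we get the variation
$$\U_j=\mathrm H_1(\varphi_j\tilde N_0)^{-1}\otimes_L\mathrm H_1(\varphi_jP).$$
The actions of $L$ on the Lie algebras show that its types at $\sigma$ are $0$ and $a_j(\sigma)$. By Step 2, the polarizable variation
\begin{equation}\label{tensor}
\bigoplus_i\ \mathrm H_1(\tilde N_i)\otimes_L\bigotimes_{j<m_i}\U_j
\end{equation}
on $\prod_jC_j$ has weight $-1$ and types $0,1$. Hence it is the homology of a polarized abelian scheme $B$. We use the lattice generated by tensor products of the given lattices, so that $B$ has a level $n_0$ structure.

Enlarge $K$ so that everything is defined over it and $B$ has good reduction at the CM point $(\varphi_j\tilde x)_j$. Put $\mathcal Q=\prod_j\varphi_j\mathcal C$. This scheme is flat over $R$, with smooth generic fiber and reduced special fiber, so it is normal. The isomorphism of $V(B)$ with the \'etale realization of \eqref{tensor} is defined over $K$, because the Galois group of $K$ acts trivially on both stalks at $(\varphi_j\tilde x)_j$. So $V(B)$ extends to a lisse sheaf on $\mathcal Q$.

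Let $\mathcal Q'$ be the normalized closure of the graph of the rational map from $\mathcal Q$ to the moduli scheme over $R$ defined by $B$. By the N\'eron--Ogg--Shafarevich criterion and the valuative criterion, $\mathcal Q'\to\mathcal Q$ is proper. It is birational, so its fibers are connected. The abelian scheme $B$ extends to $\mathcal Q'$, and so does the isomorphism of sheaves.

The special fiber of $\varphi_j\mathcal C$ is a Frobenius twist of $Z$. The relative Frobenius morphisms define a map $Z\to\mathcal Q$. The Frobenius isogenies of the reductions of $(P\times P^\vee)^4$ and $\tilde N_0$ identify the pullback of each $\U_j$ with $\U|_Z$. The scheme $Z'=Z\times_{\mathcal Q}\mathcal Q'$ is connected, and on it
\begin{equation}\label{onZ}
V(B)\cong\bigoplus_iN_i\otimes\U^{\otimes m_i}.
\end{equation}
The CM points $(\varphi_j\tilde x)_j$ and $(\varphi_j\tilde y)_j$ reduce to points $x',y'\in Z'(k)$ over $x,y$. At these two points \eqref{onZ} is composed of isogenies and of reductions of isomorphisms of CM Hodge structures. So there it is an isomorphism in $\Mot_L$.

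{\bf Step 6. The second $L$-triple.} Let $\varepsilon$ be the projector of \eqref{onZ} onto the subsheaf $\mathcal V=\bigoplus N_i\otimes\Sym^{m_i}\U$. By \eqref{strings}, the stalk of $\mathcal V$ at $x'$ is $V(X)$, and the monodromy acts on it through $\rho(\SU(U))$. Hence $\lambda$ and the $u_i$ extend to global sections on $Z'$.

Join $x'$ to $y'$ by a chain of irreducible curves in $Z'$ and normalize them. We apply Lemma \ref{endo} successively along the chain. It shows that $\varepsilon$ is an endomorphism up to isogeny, so on each curve $\mathcal V$ comes from an abelian scheme. It also applies to the action of $L$, and to the endomorphism of $\mathcal V$ that compares $\lambda$ with the polarization induced from $B$. This endomorphism is self-adjoint with positive eigenvalues, because it is so at $x'$. Thus a multiple of $\lambda$ is a polarization on each curve. We have obtained a chain of families of triples in which consecutive end fibers are isogenous.

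The last fiber has motive $V'=\bigoplus N_i\otimes\Sym^{m_i}U'$. Let us check that the transported tensors $u'_i$ are morphisms in $\Mot_L$. Each $u_i$ is an $\SL(U)$-invariant morphism into a sum of objects $N\otimes U^{\otimes e}$, where $N$ is constant along $Z'$. The invariants in $U^{\otimes e}$ form a sum of copies of $(\det U)^{\otimes e/2}$, embedded by permutations of the factors. On these invariants parallel transport is induced by \eqref{det}, which is a morphism in $\Mot_L$. This proves the assertion. The $*$-stability of the annihilator is preserved by parallel transport. So the last fiber is an $L$-triple, and (ii) follows from Corollary \ref{propagate} and Lemma \ref{isog}.

Finally, identify the realizations of $U$ and $U'$, and hence those of $V$ and $V'$, by a path from $x'$ to $y'$. Let $\beta$ be the Frobenius of $A$. Up to roots of unity and conjugation in $\SL(U)$, the Frobenius operators of $U$ and $U'$ are
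$$\diag(1,\beta)\quad\text{and}\quad\diag(\beta^\theta,\beta^{1-\theta})=\diag(1,\beta)\cdot\diag(\beta^{\theta},\beta^{-\theta}).$$
The motives $N_i$ are the same at both ends. So the Frobenius of $V'$ is conjugate under $\rho(\SL(U))\subset\mathbf G$ to $\Fr\cdot\alpha^\vee(\beta^{-\theta})$. This proves (i).
\end{proof}

\begin{lem}\label{lazy}
There is a finite composition of operators $r_{\alpha,\theta}$ that takes $\xi$ to an element annihilated by all roots.
\end{lem}

\begin{proof}
The operators are linear and fix the central elements. Treating the coordinates of $\xi$ in a basis of $\bar\Q^*\otimes\Q$ one after another, we reduce to the same assertion for a vector $\eta\in X_*(\mathbf T)\otimes\Q$.

We use induction on the rank of the root system. Fix a Weyl invariant scalar product. Omit one simple root, and let $\varpi\neq0$ be a vector in the span of the coroots that is annihilated by the other simple roots. The sum of the numbers $(w\eta,\varpi)$ over the Weyl group is zero. So $(w\eta,\varpi)(\eta,\varpi)\le0$ for some $w$. Write $w$ as a product of reflections $r_{\alpha,1}$ and apply them in turn. At the first step where the scalar product with $\varpi$ vanishes or changes sign, we use the rational value of $\theta$ that makes it zero, and stop.

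So we may assume that $(\eta,\varpi)=0$. Then $\eta$ is the sum of a central element and a combination of the remaining simple coroots, and the induction hypothesis applies.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{mainHecke}]
By Remark \ref{enlarge} it suffices to prove that every $L$-triple is bounded. By Proposition \ref{step} and Lemma \ref{lazy} we may assume that all roots annihilate its Frobenius class. Then $\Fr$ acts trivially on $\mathrm{Lie}(\mathbf G)$ for suitable $q$, and hence on the motive $\g_V$. The Lie algebra of the underlying rational triple is contained in $\g_V$. Now apply Lemma \ref{central}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainMonodromy}]
The algebras $\g_\ell^+$ are the realizations of a submotive $\g^+\subset\g$, namely the ideal generated by the image of $\mathrm{Ad}(\Fr)-1$. Frobenius acts trivially on the centralizer of $\g^+$ in $\g$, so this centralizer is spanned by elements of $\End^0(X)$. Adding them to $\bt$, we may assume that $\g^+=[\g,\g]$.

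Let $\Omega\subset M_\infty$ be the set of translates of our triple with level structures. By Theorem \ref{mainHecke} and Lemma \ref{tidy}(ii), for suitable $n$ the closure $Z$ of the image of $\Omega$ in $M_n$ carries a horizontal map that covers $\Omega$. Choose a smooth dense open subset $S_0$ of a component of $Z$ of maximal dimension. Choose a point of $S_0$ that comes from $\Omega$, and identify the rational Tate module there with $V(X)$. As in the proof of Corollary \ref{propagate}, each lattice $\gamma T(X)$ with a level structure defines a connected finite \'etale cover $S_\gamma\to S_0$ with a horizontal map. The family over $S=S_1$ has $(X,\lambda,\bt)$ as a fiber. We show that its monodromy algebra $\h_\ell$ is $\g_\ell^+$, adapting an argument of Chai \cite{Chai}.

The algebra $\h_\ell$ is semisimple \cite[Cor.~3.4.13]{Deligne} and annihilates $\bt$. So $\h_\ell\subset\g^+_\ell$. Its dimension is independent of $\ell$ \cite{Chin,DAddezio}, so it suffices to prove equality for one prime. A maximal torus of the $\Q$-group $I$ from the proof of Lemma \ref{central} is a maximal torus of every $G_\ell$. We choose $\ell$ that splits it.

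Let $\hat\h$ be the Lie algebra of the arithmetic monodromy group of $S$ over a finite field of definition. It is reductive, its derived algebra is $\h_\ell$, and it contains the Lie algebra of the Zariski closure of the group generated by $\Fr$. It is unchanged by isogenies and by dominant base changes between smooth varieties.

The group $G(\A)$ is normal in the stabilizer of $\lambda$ and $\bt$. It follows that a point of $S_\gamma$ maps into $\Omega$ whenever its image in $S_0$ does. These points are dense, so the horizontal map of $S_\gamma$ factors through $Z$. It is quasi-finite, since Hecke correspondences are finite. Hence $S_\gamma$ dominates one of the finitely many components of $Z$.

Suppose that $\gamma,\gamma'\in G_\ell(\Q_\ell)$ give the same component. Parallel transport through a common general point gives an automorphism $u$ of $V_\ell(X)$ that normalizes $\hat\h$ and satisfies $u\gamma T_\ell(X)=\gamma'T_\ell(X)$. Therefore the algebras $\gamma^{-1}\hat\h\gamma$ lie in finitely many orbits of the compact group $\GL(T_\ell(X))$. Let $\Pi$ be the projector of $\End(V_\ell(X))$ onto $\hat\h$ that is orthogonal for the trace form. We have shown that its $G_\ell(\Q_\ell)$-orbit is relatively compact. A bounded polynomial on $\Q_\ell$ is constant, so all root subgroups of $G_\ell$ fix $\Pi$. Thus $\g_\ell^+$ normalizes $\hat\h$.

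Let $\mathfrak s$ be a simple ideal of $\g^+_\ell$. Since $\Fr$ does not centralize $\mathfrak s$, the ideal $\mathfrak s\cap\hat\h\supset[\mathfrak s,\hat\h]$ of $\mathfrak s$ is nonzero. So $\mathfrak s\subset\hat\h$, and hence $\mathfrak s\subset[\hat\h,\hat\h]=\h_\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainLie}]
The $\h_\ell$ are the realizations of a submotive $\h$, and the orthogonal projector onto $\h$ is a rational Tate class. Its annihilator in $\mathfrak{sp}(h_1(X))$ is $\h\oplus\mathfrak z$, where $\mathfrak z$ is the centralizer of $\h$. A Cartan subalgebra $\tor$ of $\mathfrak z\cap\End^0(X)$ spans a Cartan subalgebra of each $\mathfrak z_\ell$. Let $\bt$ consist of the projector and a basis of $\tor$. Then $\g=\h\oplus\tor$ and $\g^+=\h$, and Theorem \ref{mainMonodromy} applies.
\end{proof}

\begin{ex}\label{example}
Let $\mathfrak k$ be a split simple Lie algebra over $\Q$ and $\Lambda$ a faithful representation, with a positive definite contravariant form. Choose a nonzero element of the coroot lattice. It defines gradings $\mathfrak k=\bigoplus\mathfrak k_j$ and $\Lambda=\bigoplus_{|j|\le w}\Lambda_j$, where we take $w$ minimal.

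Let $L$ be large and contain an imaginary quadratic field in which $p$ splits. By Subsection \ref{slopes}, $\Mot_L$ has rank one objects $A$ of slopes $\pm1/(2w)$ and $N$ of slope $1/2$. The slopes of
$$V=\bigoplus_j\Lambda_j\otimes A^{\otimes j}\otimes N$$
lie in $[0,1]$, so $V=h_1(X)$ for a polarized abelian variety $X$, which has positive $p$-rank. The submotive $\bigoplus\mathfrak k_j\otimes A^{\otimes j}$ of $\End_L(V)$ is a $*$-stable Lie subalgebra. Its skew-adjoint part satisfies the hypotheses of Corollary \ref{mainLie}.

Hence $X$ lies in a connected family whose monodromy algebra becomes a sum of $[F:\Q]$ copies of $\mathfrak k$ over $\bar\Q_\ell$. If $\mathfrak k$ is exceptional, for instance of type $E_8$, then no complex family of abelian varieties has such monodromy, by Satake's classification \cite{Satake}.
\end{ex}

\end{document}
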